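\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
\newtheorem*{thmgs}{Theorem GS}
\newtheorem*{thmis}{Theorem IS}
\numberwithin{equation}{section}
\def\K{{\mathbb K}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\wt{{\rm wt}}

\title{Optimal $k$-step nilpotency of algebras\\ with relations of any fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $s\geq2$. We prove that if $n$ is large in terms of $s$ alone, then for every $d$ a generic associative algebra over an infinite field with $n$ generators and $d$ relations of degree $s$ attains the Golod--Shafarevich bound in every degree. This gives, for all $k$ simultaneously, the exact number of relations of degree $s$ needed for $k$-step nilpotency. The algebra is finite dimensional precisely when $d>(s-1)^{s-1}n^s/s^s$. For $s=2$, the result removes the error term from a theorem of Iyudu and Shkarin.
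\end{abstract}

\section{Introduction}

In what follows $\K$ is an infinite field and $s\geq2$ is a fixed integer. An {\it $(n,d)$-algebra} is a $\K$-algebra $R$ presented by $n$ generators and $d$ homogeneous relations of degree $s$. Its Hilbert series is $H_R(z)=\sum(\dim R_j)z^j$, and $R$ is {\it $k$-step nilpotent} if $R_k=\{0\}$. Power series are compared coefficientwise, and $|a(z)|$ is the series $a(z)$ cut off just before its first non-positive coefficient. We write $x^+=\max\{x,0\}$. The following estimate is classical \cite{gosh,popo}.

\begin{thmgs}
Every $(n,d)$-algebra $R$ satisfies $H_R(z)\geq|(1-nz+dz^s)^{-1}|$.
\end{thmgs}

For real $x>0$, let $(1-nz+xz^s)^{-1}=\sum c_j(x)z^j$. While the coefficients are positive, their ratios $r_j=r_j(x)=c_j(x)/c_{j-1}(x)$ satisfy
\begin{equation}\label{rec}
r_1={\dots}=r_{s-1}=n,\qquad r_j=n-\frac{x}{r_{j-1}\cdots r_{j-s+1}}\quad(j\geq s).
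\end{equation}
The right-hand side increases with the earlier ratios and decreases with $x$. We call this the {\it comparison principle}. It shows that the ratios do not increase with $j$. It also shows that for $k\geq s$ there is a number $\phi_{s,k}$, independent of $n$, such that $c_0(x),\dots,c_k(x)$ are all positive exactly when $x<\phi_{s,k}n^s$. At $x=\phi_{s,k}n^s$ we have $r_k=0$. Set
$$
\phi=\frac{(s-1)^{s-1}}{s^s},\qquad d^*=\phi n^s,\qquad r^*=\frac{s-1}{s}\,n.
$$
The function $F(r)=r^{s-1}(n-r)$ attains its maximum $d^*$ on $[0,n]$ at $r^*$, and so $\phi_{s,k}$ decreases to $\phi$. For instance, $\phi_{2,k}=\frac14\cos^{-2}\frac{\pi}{k+1}$, while $\phi_{3,k}=1,\frac12,\frac13,2-\sqrt3$ for $k=3,4,5,6$.

Anick \cite{ani1} conjectured that Theorem~GS is sharp for $s=2$, and proved this for $d\leq n^2/4$ and for $d\geq n^2/2$. The range $d\geq4(n^2+n)/9$ is covered in \cite{na}. Wisliceny \cite{wis} found finite dimensional quadratic algebras with $n^2/4+O(n)$ relations. The work closest to ours is \cite{is}, where Iyudu and Shkarin prove the following.

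\begin{thmis}
For all $n$ and all $k\geq2$, there is a $k$-step nilpotent quadratic algebra with $n$ generators and at most $\phi_{2,k}n^2+\frac{1+\phi_{2,k}}2n+\frac14$ relations.
\end{thmis}

They conjecture that $\lceil\phi_{2,k}n^2\rceil$ relations suffice. They verify this for $k=4$ when $n$ is a Fibonacci number \cite{is}, and for $k=5$ \cite{five}. A version of the quadratic problem, with independent relations at different positions of a word, is studied in \cite{cm}.

\subsection{Results}

A property holds for a {\it generic} $(n,d)$-algebra if it holds on a non-empty Zariski open subset of the space of coefficients of the relations.

\begin{theorem}\label{main}
For each $s\geq2$ there is $n_0(s)$ with the following property. If $n\geq n_0(s)$, $0\leq d\leq n^s$ and $j\geq0$, then for a generic $(n,d)$-algebra $R$, $\dim R_j$ is the coefficient of $z^j$ in $|(1-nz+dz^s)^{-1}|$.
\end{theorem}

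Thus, for $d>d^*$, a generic algebra has Hilbert series $|(1-nz+dz^s)^{-1}|$, which is a polynomial. For $d\leq d^*$, relations with algebraically independent coefficients give the series $(1-nz+dz^s)^{-1}$. Note that $n_0(s)$ depends on neither $d$ nor $j$, although the degrees involved can be of order $n^{s/2}$.

\begin{corollary}\label{cor}
Let $n\geq n_0(s)$. For every $k\geq s$, the least $d$ for which a $k$-step nilpotent $(n,d)$-algebra exists is $\lceil\phi_{s,k}n^s\rceil$. The least $d$ for which a finite dimensional one exists is $\lfloor\phi n^s\rfloor+1$.
\end{corollary}

The case $s=2$ confirms Anick's conjecture, and the two conjectures that close \cite{is}, for large $n$ and infinite fields. Our $n_0(s)$ is very large, and the proof does not cover smaller $n$.

The proof compares $R$ with a monomial model in which the forbidden subwords depend on their position. The idea of letting one relation act through different monomials at different positions is taken from \cite{is}. To avoid rounding losses, we add rare words that can be forbidden one at a time, and a small family of relations that performs arithmetic on intervals of basis vectors. This family uses Higman's linearization trick \cite{hig}. It also recreates its own basic operations at each step, in the manner of the self-simulating tilings of \cite{drs}. The remaining error is controlled by Baker's theory of linear forms in logarithms.

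We now describe the model. From here on $n$ is large, and all implied constants depend only on $s$. Put
$$
t=\lceil\log^5n\rceil,\quad \theta=\lceil\sqrt n\,\rceil,\quad \beta=\lceil n^{1-1/(3s)}\rceil,\quad \rho=\lceil n^{1-1/(6s)}\rceil .
$$

\begin{definition}
Split the set $V$ of $n$ generators into the following disjoint parts.
\begin{itemize}
\item A set $O$ of size $\lceil\phi n/4\rceil$.
\item Sets $X=X_0\cup X_1\cup{\dots}\cup X_{t^2}$ and $Z=Z_0\cup Z_1$, where $|X_0|=|Z_0|=\rho$ and the other parts have size $\rho t^3$.
\item The {\it chains}. A chain of length $L$ is a sequence of classes $\Xi_1,\dots,\Xi_L$ of letters. For each $0\leq i\leq t$ we take a chain of length $s+i$ whose last $s$ classes have size $\beta$ and whose other classes have size $1$. For each $1\leq i\leq t$ we take a second such chain, except that its first class has size $\theta$.
\item The set $Y$ of all remaining letters.
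\end{itemize}
Letters in the classes $\Xi_h$ with $h\geq2$ are {\it special}. A {\it window} is a word of length $s$. A window ending in $\Xi_h$ is {\it proper} if its last $\min\{h,s\}$ letters come from consecutive classes of that chain. A proper window ending in the last class is a {\it coin}. The $\beta^s$ coins of each chain are ordered lexicographically.
\end{definition}

\begin{definition}
A {\it schedule} of length $K>s$ is a sequence $E_s\subseteq{\dots}\subseteq E_K=V^s$ of sets of {\it dead} windows. For $j<K$, the set $E_j$ must consist of
\begin{itemize}
\item the windows ending in a letter of some $Y_j\subseteq Y$ and, if $j>s$, those ending in $Z$;
\item the improper windows ending in a special letter;
\item a final segment of the coins of each chain.
\end{itemize}
Let $D_s=E_s$ and $D_j=E_j\cup V^{s-2}OX_0$ for $j>s$. Position $j\geq s$ of a word is {\it bad} if the window ending there lies in $D_j$. A word is {\it good} if it has no bad positions. It is {\it admissible} if it is good and has no prefix in $O^{s-1}Z_0$. Let $m_j$ be the number of admissible words of length $j$, and put
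$$
\delta_j=nm_{j-1}-dm_{j-s}-m_j\qquad(s\leq j\leq K).
$$
The schedule is {\it balanced} for $d$ if $|Y_s|\geq\phi n/2$, if $m_j\geq\phi nm_{j-1}/2$ for $1\leq j<K$, and if $|\delta_j|\geq m_{j-s-t}$ for $s+t<j\leq K$.
\end{definition}

Our main tool is the following.

\begin{theorem}\label{tool}
Let $d\geq d^*/2$. Given a schedule of length $K$ that is balanced for $d$, there is an $(n,d)$-algebra $R$ such that
\begin{equation}\label{ineq}
\dim R_j\leq m_j+\sum_{i=s}^j\delta_i^+\dim R_{j-i}\qquad(j\leq K).
\end{equation}
\end{theorem}

\section{Numerical and combinatorial lemmas}

\begin{lemma}\label{gaps}
Let $d^*+s^{-s}/2\leq x\leq n^s$. Suppose that $r_1,\dots,r_J\geq\phi n/2$ satisfy $(\ref{rec})$ with $x$ replaced at step $j$ by $x_j$, where $|x_j-x|\leq n^{-s}$. For $s\leq j\leq J$ put
$$
g_j=r_{j-1}-r_j,\qquad \psi_j=\frac{(r_j-r^*)^2}{n}+\frac{x-d^*}{n^{s-1}}.
$$
Then $g_j\asymp\psi_j$, $n/j^2=O(g_j)$, and $g_{j-a}=O(a^2g_j)$ for $1\leq a\leq j-s$. Moreover, $J=O(n^{s/2})$ and $\sum_j\min\{1,g_j\}=O(\sqrt n)$.
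\end{lemma}

\begin{proof}
Let $\Pi_j=r_{j-1}\cdots r_{j-s+1}$. We have $g_s\asymp n$, and for $j>s$
$$
g_j=\frac{x}{\Pi_j}\cdot\frac{r_{j-s}-r_{j-1}}{r_{j-s}}+O(n^{1-2s}).
$$
Assume inductively that $g_i\asymp\psi_i$ for $s\leq i<j$. Since $\psi_i\geq s^{-s}n^{1-s}/2$, we get $g_j\asymp r_{j-s}-r_{j-1}$, with constants that do not depend on those in the hypothesis. Hence $r_{j-s+1}-r_j\asymp g_j$, which is also true for $j=s$. It follows that
$$
x_j-F(r_j)=(\Pi_j-r_j^{s-1})(n-r_j)\asymp n^{s-1}g_j.
$$
As $d^*-F(r)\asymp n^{s-2}(r-r^*)^2$ on $[0,n]$, this gives $g_j\asymp\psi_j$.

Next, $|\psi_j^{1/2}-\psi_{j-1}^{1/2}|\leq g_j/\sqrt n$, so $\psi_j^{-1/2}-\psi_{j-1}^{-1/2}\leq O(n^{-1/2})$. Together with $\psi_i=O(n)$ and $\psi_s\asymp n$, this yields the next two estimates.

For the last two, cut $[0,n]$ into intervals of length $\ell$, starting from $r^*$ in both directions. Take $\ell=n^{1-s/2}$. An interval at distance $h\ell$ from $r^*$ contains $O(1+n^{s/2}/(h^2+1))$ of the $r_j$, and summing bounds $J$. Now take $\ell=\sqrt n$. Such an interval contributes $O(1+\sqrt n/(h^2+1))$ to $\sum\min\{1,g_j\}$, and we sum again.
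\end{proof}

We shall also use a direct consequence of (\ref{rec}):
\begin{equation}\label{low}
x<\phi_{s,k}n^s\quad\Longrightarrow\quad r_j(x)>x/n^{s-1}\ \ \text{for }j<k.
\end{equation}

The next proof relies on the following case of the Baker--W\"ustholz theorem \cite{bw}. Let $\alpha_1,\alpha_2$ be non-zero algebraic numbers of degree at most $D$ and logarithmic height at most $h$, where $h\geq2$. Let $B\geq2$ be an integer. Then $1+\alpha_1\alpha_2^B$ is either zero or at least $\exp(-C(D)h^2\log B)$ in modulus.

\begin{lemma}\label{dio}
If $k\geq t$ and $d>d^*$ is an integer, then $|d-\phi_{s,k}n^s|>\exp(-\log^4n)$.
\end{lemma}

\begin{proof}
Suppose not, and let $x$ range between $d$ and $\phi_{s,k}n^s$. Since $d-d^*\geq s^{-s}$, we have $x-d^*\geq s^{-s}/2$. Then (\ref{low}) and Lemma~\ref{gaps} give $k=O(n^{s/2})$. Since $k\geq t$, we also have $x/n^s=\phi+o(1)$.

Consider $P_x(z)=z^s-nz^{s-1}+x$. The polynomial $P_{d^*}(r^*w)$ is proportional to $(w-1)^2\sum_{i=0}^{s-2}(i+1)w^i$. By the Enestr\"om--Kakeya theorem, the roots of the last factor have modulus less than $1$. So $P_x$ has two roots $\zeta,\overline\zeta$ close to $r^*$, and its other roots are smaller in modulus by a fixed factor. These two roots are not real, because $P_x$ has no positive roots. From $P_x(r^*)=x-d^*$ we get $|\zeta-r^*|\geq n^{-O(1)}$.

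Partial fractions give
$$
c_k(x)=\sum_{P_x(z)=0}\frac{z^{k+1}}{s(z-r^*)}.
$$
Put $\alpha_1=(\overline\zeta-r^*)/(\zeta-r^*)$ and $\alpha_2=\zeta/\overline\zeta$. At $x=\phi_{s,k}n^s$ the sum vanishes, so $1+\alpha_1\alpha_2^{k+1}$ is exponentially small in $k$. The derivative of this quantity in $x$ is at most $n^{O(1)}$ in modulus. Therefore at $x=d$
$$
|1+\alpha_1\alpha_2^{k+1}|\leq\exp\bigl(-\tfrac12\log^4n\bigr).
$$
For $x=d$, the numbers $\alpha_1,\alpha_2$ have degree at most $s^2$ and height $O(\log n)$. The Baker--W\"ustholz theorem forces $\alpha_1\alpha_2^{k+1}=-1$. The height of $\alpha_2$ is then $O(\log n/k)\leq1$, so by Northcott's theorem $\alpha_2$ lies in a finite set independent of $n$. This is impossible, since $\alpha_2\neq1$ and $\alpha_2=1+o(1)$.
\end{proof}

In the last lemma all intervals consist of integers. Let $2\leq u\leq v$ and let $\Lambda$ be a finite set of {\it labels}. Consider the vector space with basis $\Lambda\times[0,v)$. A {\it block} is a set $\{a\}\times([bu,(b+1)u)\cap[0,v))$; it is {\it full} if it has $u$ elements.

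A {\it shift} is a partial map $\nu\mapsto\nu+e$ of $[0,u)$ to itself, where $|e|<u$ and $|e|$ is zero or a power of $2$. A {\it gate} is a partial map $[0,u)\to[0,v)$ consisting of a shift followed by $\nu\mapsto bu+\nu$. Undefined values are read as the zero vector. A {\it rule} is a formal linear combination $\sum\lambda_{a,\Gamma}(a,\Gamma)$ of pairs of a label and a gate. It imposes the $u$ relations $\sum\lambda_{a,\Gamma}(a,\Gamma\nu)=0$, one for each $\nu\in[0,u)$.

A {\it piece} is a family of vectors $(a,\nu)$, or of vectors $(a,\nu)-(a',\nu+e)$, where $\nu$ runs over an interval and each of the terms stays within one block.

\begin{lemma}\label{rules}
Suppose that we are given $D$ vectors, namely the elements of some full blocks and $\pi$ pieces that do not meet these blocks. Suppose that at least $30\pi\log_2u$ of the given full blocks are declared spare. Then, for every $p$, there are $p$ rules and $(D-pu)^+$ further relations modulo which
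\begin{itemize}
\item all the given vectors outside the spare blocks vanish;
\item each element of a spare block is zero or equals a basis vector outside the given full blocks.
\end{itemize}
\end{lemma}

\begin{proof}
One rule kills one full block. If there are more than $p$ given full blocks, kill $p$ of them and impose the other $D-pu$ vectors as further relations.

Otherwise, assign one rule to each given full block. Lay the pieces end to end along the copies of $[0,u)$ belonging to the remaining rules. The vectors that do not fit become the further relations. Each piece is cut at most once. So the remaining rules are required to contain at most $4\pi$ terms in all. Each term maps a subinterval of $[0,u)$ by a translation into a block and vanishes elsewhere.

The map that translates $[\alpha,\alpha+h)$ onto $[\alpha',\alpha'+h)$ within $[0,u)$, and vanishes elsewhere, is obtained by moving down by $\alpha$, up by $u-h$ and down by $u-h-\alpha'$. Hence it is a product $\Gamma_l\cdots\Gamma_1$ of $l\leq3\lceil\log_2u\rceil+1$ shifts. Give this term its own spare blocks $B_1,\dots,B_l$, and let $B$ be its target block. Regard each block as a map defined on $[0,u)$. Replace the term by $B_1\Gamma_1$, and change the rules assigned to $B_1,\dots,B_l$ to
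$$
B_1-B_2\Gamma_2,\quad\dots,\quad B_{l-1}-B_l\Gamma_l,\quad B_l-B.
$$
Modulo these rules, $B_1\Gamma_1=B\Gamma_l\cdots\Gamma_1$, and the blocks $B_i$ are expressed through $B$. There are enough spare blocks to do this for all the terms.
\end{proof}

\section{Proof of Theorem~\ref{tool}}

Put $p=|O||X_0|$ and $p'=|O|^{s-1}|Z_0|$. We use elements
$$
f_e\in e+\K V(X\setminus X_0)\quad(e\in OX_0),\qquad f'_e\in e+\K V^{s-1}Z_1\quad(e\in O^{s-1}Z_0),
$$
whose {\it tails} $f_e-e$ and $f'_e-e$ will be chosen later.

\subsection{The model}

For a word $w$, let $\hat w$ be obtained by replacing each factor $e\in OX_0$ that ends at a position greater than $s$ by $f_e$. Compare words lexicographically from the right, with the letters of $X_0$ largest. Then $\hat w$ is $w$ plus smaller words, so the $\hat w$ form a basis of the free algebra.

For a window $y$, put $\tilde y=y'f_e$ if $y=y'e$ with $e\in OX_0$, and $\tilde y=y$ otherwise. Let $\tau(y)$ be the least $j$ with $y\in D_j$. The change of basis keeps the last $X$-letter of a word in $X$ and fixes everything after it. Since no chain contains a letter of $X$, we obtain the following.

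\smallskip
\noindent$(*)$ If $w$ is a non-empty word, then $w\tilde y$ is a combination of elements $\hat z$ such that the last window $y'$ of $z$ has the same last letter as $y$ and $\tau(y')=\tau(y)$.
\smallskip

Put $I_j=0$ for $j<s$, and for $s\leq j\leq K$ define
$$
I_j=I_{j-1}V+\K V^{j-s}\{\tilde y:y\in D_j\}+\K V^{j-s}\{f'_e\}.
$$

We claim that $I_j$ is spanned by $\{f'_e\}V^{j-s}$ and the $\hat w$ with $w$ not good. First, the span of these $\hat w$ is closed under right multiplication by letters. Indeed, $\hat wa=\widehat{wa}$ unless $wa=w'e$ with $e\in OX_0$. In that case $w'$ is not good, and induction applies to $\hat wa=\widehat{w'e}-\widehat{w'}(f_e-e)$. Next, by $(*)$ this span contains the other generators of $I_j$ for $j>s$. Conversely, if the first bad position of $w$ is $i$, then $\hat w\in I_iV^{j-i}$. This proves the claim.

All the words in $f'_e$ are good and have the same good continuations. Consequently, {\it the admissible words form a basis of $\K V^j/I_j$, whatever the tails are.}

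\subsection{One step}

Take scalars $\lambda_{h,y}$ for $1\leq h\leq d-p'$ and $y\in V^s$, and put
$$
q_{h,j}=\sum_{y\in D_j}\lambda_{h,y}\tilde y,\qquad I'_j=I_{j-1}V+\K V^{j-s}\{q_{h,j}\}+\K V^{j-s}\{f'_e\}\subseteq I_j.
$$

\begin{lemma}\label{cover}
For generic tails and generic $\lambda_{h,y}$, we have $\dim I_j/I'_j\leq\delta_j^+$ for $s\leq j\leq K$.
\end{lemma}

\begin{proof}
Since $\dim I_j$ does not depend on the parameters, the inequality is an open condition. It suffices to give one example for each $j$. The case $j=s$ is a dimension count, so let $j>s$ and put $C=I_j/I'_j$. We work from right to left.

\medskip\noindent{\it Strings.}
A {\it string at $i$} is a word $\nu$ placed at positions $i,\dots,j$. If its last two letters form $e\in OX_0$, they are read as $f_e$. We write $\nu\equiv\nu'$ if $V^{i-1}(\nu-\nu')\subseteq I'_j$. An admissible word $w$ of length $i-1$ {\it fits} $\nu$ if $w\nu$ has no dead window ending at any of the positions $i,\dots,j-1$. Let $\wt(\nu)$ be the number of words that fit. Modulo $I'_j$, the set $V^{i-1}\nu$ spans a space of dimension at most $\wt(\nu)$.

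Call $\nu$ {\it plain} if $\wt(\nu)=m_{i-1}$, and {\it special} if $0<\wt(\nu)<m_{i-1}$. A special string begins with a special letter. Its {\it head} is its longest initial segment that runs through consecutive classes of a chain and stops before position $j$. Its {\it type} is the pair of classes in which the head begins and ends. There are $n^{o(1)}$ types. The head determines which words fit.

We list special strings by type, and within a type in lexicographic order of heads. The coins that are not dead form initial segments. Hence, for a given word $w$, the strings $\nu$ of one type with $\wt(w\nu)>0$ form an interval in the list.

Put $\sigma_i=pm_{i-2}$ for $i>s$ and $\sigma_i=p'$ for $i\leq s$. For a string $\nu$ at $i>s$, sorting the words that fit by their last letter gives
\begin{equation}\label{wt}
\wt(\nu)=\sum_{a\in V}\wt(a\nu)-\begin{cases}\sigma_{i-1}&\text{if $\nu$ is plain,}\\0&\text{otherwise.}\end{cases}
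\end{equation}

\medskip\noindent{\it The data of a stage.}
Each stage has a position $i$, a set of strings at $i$ of positive weight, called {\it rows}, and a {\it budget} $b$. The left multiples of the rows span $C$. Put
$$
\mathcal G=X,\ \ \omega=1\quad\text{if }i>s;\qquad \mathcal G=O^{s-i}Z,\ \ \omega=n^{s-i}\quad\text{if }i\leq s.
$$
Let $P$ be the set of strings $\nu$ such that $\mathcal G\nu$ consists of rows, and let $u=|P|$. The rows in $\mathcal GP$ are plain. We shall maintain two properties: there are at most $n^{o(1)}\beta\omega u$ special rows, and
\begin{equation}\label{inv}
\delta_j=\sum_{\nu\text{ a row}}\wt(\nu)-bm_{i-1}-\sigma_iu.
\end{equation}

At the first stage, $i=j-s+1$ and $b=d$. The rows are the windows in $D_j$ of positive weight that have no factor from $OX_0$ ending strictly between positions $s$ and $j$. By the description of $I_j$, their left multiples span $C$.

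To check (\ref{inv}), note that $nm_{j-1}-m_j$ counts the words of length $j$ that are not admissible but whose prefix of length $j-1$ is. These are the products $w\nu$, where $\nu$ is a row and $w$ fits it, with $\sigma_iu$ exceptions. The exceptions have a factor from $OX_0$ ending at $i$ if $i>s$, and a prefix from $O^{s-1}Z_0$ if $i\leq s$. Finally, $P$ contains all strings of the form $O\cdots OY_s$, so $\omega u\asymp n^{s-1}$. This gives the bound on special rows.

\medskip\noindent{\it The demands of a stage.}
Put $\rho_0=\lfloor(\phi/4)^{s-1}\rho/2\rfloor$, so that
\begin{equation}\label{rho}
2\rho_0n\leq p,\qquad 2\rho_0n^{s-1}\leq p'\leq\rho n^{s-1}.
\end{equation}
Let $\mu$ be the number of plain rows minus $b$, and let $\kappa$ be the integer in $[\rho_0\omega u,\rho\omega u]$ nearest to $\mu$. We select $\kappa$ plain rows and all the special rows, and call them {\it nodes}. Their number $v$ is at most $2\kappa$. We number them by $[0,v)$, with the plain nodes first, and we number $P$ by $[0,u)$.

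If $i>s$ and $\mu>\rho u$, the plain nodes are the rows in $X_0P$. We demand that all other plain rows be $\equiv0$.

In the other cases, attach to the gates $\Gamma:[0,u)\to[0,v)$ distinct {\it keys} $\gamma_\Gamma\in\mathcal G$. At the $l$th stage the keys are taken from $X_l$ if $i>s$, and from $O^{s-i}Z_1$ if $i\leq s$. We shall see that at most $t^2$ stages have $i>s$. So $\log u=O(t^2\log n)$, and there are enough keys. The plain node number $au+\nu$ is the row $\gamma_\Gamma\nu$, where $\Gamma$ is the gate $\nu\mapsto au+\nu$. We demand
$$
\gamma_\Gamma\nu\equiv\Gamma\nu\qquad(\nu\in P),
$$
and that all remaining plain rows be $\equiv0$.

In each case there are $b+\mu-\kappa$ non-trivial demands, one for each plain row that is not a node. A row outside $\mathcal GP$ is allowed to be a combination of nodes instead of being $\equiv0$. With this relaxation, we claim that the demands can be met after imposing $(\mu-\kappa)^+$ extra relations between rows. Factoring out the left multiples of one extra relation lowers $\dim C$ by at most $m_{i-1}$.

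At the first stage, the elements $f'_e$ express the $p'$ rows in $O^{s-1}Z_0$ through rows ending in $Z_1$, whatever the tails are. These $p'$ rows lie outside $\mathcal GP$. The $d-p'$ elements $q_{h,j}$ can be arbitrary combinations of rows. So the claim holds there. It is verified for later stages in Case~2 below.

Once the demands are met, the left multiples of the nodes span the resulting quotient of $C$. By (\ref{inv}), the number $\Sigma=\sum_{\nu\text{ a node}}\wt(\nu)$ satisfies
\begin{equation}\label{inv2}
\delta_j=(\mu-\kappa)m_{i-1}+\Sigma-\sigma_iu.
\end{equation}

\medskip\noindent{\it Case 1: $i>s$ and $\mu>\rho u$.}
For $\nu\in P$ and $e\in OX_0$, we have $f_e\nu\equiv0$ and $(X\setminus X_0)\nu\equiv0$. Hence $e\nu\equiv0$. So, for a plain node, only prefixes not ending in $O$ are needed, and there are $m_{i-1}-|O|m_{i-2}$ of them. The quotient thus has dimension at most $\Sigma-pum_{i-2}$. By (\ref{inv2}), $\dim C\leq\delta_j$, and we stop.

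\medskip\noindent{\it Case 2: $i>s$ and $\rho_0u\leq\mu\leq\rho u$.}
Here $\kappa=\mu$ and there are no extra relations. We pass to position $i-1$. The new rows are the strings $a\nu$ of positive weight, where $a\in V$ and $\nu$ is a node. The new budget is $pu$, and the new set $P$ is the set of plain nodes. Formulae (\ref{wt}) and (\ref{inv2}) give (\ref{inv}) for the new stage. There are at most $n^{o(1)}\beta v$ new special rows. Within a type, we list them by their first letter and then in the previous order.

Suppose that the stage just completed is the $l$th. For $\nu$ in the old set $P$, we have $x\nu\equiv0$ for every $x\in X$ that is not a key. So the relations $f_e\nu\equiv0$ involve only the components of the tails in $\K VX_l$. These components have not been used before. We can therefore choose them to impose any $p$ rules on $V\times[0,v)$.

To apply Lemma~\ref{rules}, we count the pieces in the new demands. For a label $a$ whose rows are to be $\equiv0$, the plain nodes give full blocks and one more piece. The special nodes matter only for the $n^{o(1)}\beta$ labels in chains. For each of these they give $n^{o(1)}$ intervals of total length at most $2\rho u$.

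There are $n^{o(1)}\rho$ new keys, each with at most $\rho u$ rows. The map sending the number of a new node to its pair $(a,\nu)$ is a translation on each of at most $n^{o(1)}\rho$ intervals. Hence, after cutting at the ends of blocks, all the demands consist of full blocks and at most $n^{o(1)}\rho^2$ pieces.

We declare spare the full blocks with labels in $O$. There are at least $|O|\rho_0\asymp n\rho$ of them, which is enough. Lemma~\ref{rules} now proves the claim for the new stage.

\medskip\noindent{\it Case 3: $i>s$ and $\mu<\rho_0u$.}
Again there are no extra relations. By (\ref{rho}), there are at most $nv\leq2\rho_0nu\leq pu$ rows at position $i-1$. We demand that all of them be $\equiv0$ and apply Lemma~\ref{rules} as in Case~2. This gives $C=0$, and we stop.

\medskip\noindent{\it Case 4: $i\leq s$.}
Take $V^{i-1}$ as the set of labels. Exactly $\Sigma$ pairs of a label and a node fit, and we demand that all of them vanish. For $\nu\in P$ we have $O^{s-i}Z_0\nu\equiv0$. So, by choosing the tails of the $f'_e$, we can make the relations $f'_e\nu=0$ impose any $p'$ rules. Each label gives at least $\rho_0\omega$ full blocks and at most $n^{o(1)}\beta\omega$ pieces. Declaring all these full blocks spare, we get from Lemma~\ref{rules}
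$$
\dim C\leq(\mu-\kappa)^+m_{i-1}+(\Sigma-p'u)^+.
$$
By (\ref{rho}), $\mu>\kappa$ implies $\Sigma\geq p'u$, and $\mu<\kappa$ implies $\Sigma\leq p'u$. Thus (\ref{inv2}) gives $\dim C\leq\delta_j^+$, and we stop.

\medskip
It remains to show that Case~2 cannot occur at stage $l=t^2$. If it did, we would have $j>s+t$, $i=j-s+2-l$ and $u\leq n^{s-1}\rho^{l-1}$. Then (\ref{inv2}) would give
$$
|\delta_j|\leq n^{s+1}\rho^{l}m_{i-1}\leq n^{s+1}\rho^l(\phi n/2)^{t+1-l}m_{j-s-t}<m_{j-s-t}.
$$
This is impossible for a balanced schedule.
\end{proof}

\subsection{All steps at once}

Fix parameters satisfying Lemma~\ref{cover}. For each $i$, choose a set $U_i$ of at most $\delta_i^+$ words of length $i$, each with first bad position $i$, such that $I'_i$ and the $\hat z$ with $z\in U_i$ span $I_i$.

Give the letters of $O$ {\it rank} $1$, the letters of $\Xi_h$ in a chain of length $L$ rank $L-h$, and all other letters rank $0$. For a window $y$ whose last letter has rank $h$, put
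$$
\alpha(y)=\tfrac12\,10^{\tau(y)}\ \ \text{if }\tau(y)<K,\qquad \alpha(y)=\tfrac12\,10^{K+h}\ \ \text{if }\tau(y)=K.
$$
If $h\geq1$, then $\tau(y)\in\{s,K\}$. Let $\epsilon$ be an indeterminate, and let $R$ be the algebra over $\K(\epsilon)$ with the $d$ relations
$$
f'_e,\qquad q_h=\sum_{y\in V^s}\lambda_{h,y}\,\epsilon^{\alpha(y)}\tilde y.
$$
It suffices to prove (\ref{ineq}) for this algebra. Indeed, $\K$ is infinite, so $\epsilon$ can be specialized in $\K$ without changing $\dim R_j$ for $j\leq K$.

Read a word $w$ from left to right. At position $i\geq s$, consider the window $\overline y$ ending there, with the previously marked letters replaced by a new symbol $*$. We apply the definitions of $D_i$, $\tau$ and $\alpha$ to such windows as they stand. If $\overline y\in D_i$, then {\it mark} position $i$ and charge $10^i-\alpha(\overline y)$. Let $W(w)$ be the total charge.

A word has no marks exactly when it is good. Charges at positions below $K$ are positive, and letters of $O$ are not marked there. Replacing marked letters by $*$ cannot increase $\tau$ or $\alpha$.

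Give $\epsilon^a\hat w$ the {\it order} $a+W(w)$. The {\it initial form} of an element is its part of lowest order, with $\epsilon$ set to $1$. The initial forms of a subspace over $\K(\epsilon)$ span a space of the same dimension over $\K$.

Fix $j\leq K$ and $s\leq i\leq j$. For a word $v$ placed at positions $i+1,\dots,j$, let $\hat v$ be obtained by replacing all its factors $e\in OX_0$ by $f_e$. Let $W_v$ be its charge when it is preceded by symbols $*$. For a word $z$ of length $i$ we have two facts.
\begin{itemize}
\item[(a)] If the last letter of $z$ is marked or has rank $0$, then $\hat z\hat v=\widehat{zv}$ and $W(zv)=W(z)+W_v$.
\item[(b)] If the last letter of $z$ is unmarked and has rank $h\geq1$, then $\hat z\hat v$ has order at least $W_v-2\cdot10^{K+h-1}$.
\end{itemize}
Fact (a) is immediate. In (b), suppose first that the letter lies in a chain. The charges on $v$ then differ from those in $W_v$ only while $v$ continues this chain, and the letters involved have rank less than $h$. If the letter lies in $O$, there is a difference only when $v=xv'$ with $x\in X_0$. In that case $\hat zx$ is a combination of basis elements ending in $X$, and (a) bounds the order below by $W_{v'}\geq W_v-10^K$.

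Let $w$ be a good word of length $i-s$. Consider a component $\epsilon^{\alpha(y)}\hat z\hat v$ of $wq_h\hat v$, obtained by expanding $w\tilde y$ in our basis.
\begin{itemize}
\item Suppose that position $i$ of $z$ is marked. By $(*)$ and (a), the order is at least $10^i+W_v$. Equality holds exactly when there are no earlier marks, and then $y\in D_i$.
\item Suppose that it is not marked. Then $\tau(y)>i$. If the last letter has rank $0$, the order is at least $\frac12 10^{i+1}+W_v$. Otherwise $\tau(y)=K$, and by (b) the order again exceeds $10^i+W_v$.
\end{itemize}
So the part of $wq_h\hat v$ of order $10^i+W_v$ is either zero or gives its initial form. This part is congruent to $wq_{h,i}\hat v$ modulo $I_{i-1}V^{j-i+1}$.

All windows in $f'_e$ end in $Z$ and have the same value of $\alpha$. So, in the same way, $wf'_e\hat v$ is congruent modulo $I_{i-1}V^{j-i+1}$ to zero or to its initial form. Finally, for $z\in U_i$, the element $\hat z\hat v$ is its own initial form.

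Let $\mathcal J$ be the sum of the ideal of relations of $R$ and the right ideal generated by the $\hat z$ with $z\in\bigcup U_i$. Induction on $i$ shows that the initial forms of $\mathcal J_j$ span a space containing $I_iV^{j-i}$. Taking $i=j$, we see that $\mathcal J_j$ has codimension at most $m_j$. The image of $\mathcal J_j$ in $R_j$ has dimension at most $\sum_i|U_i|\dim R_{j-i}$. This proves (\ref{ineq}), and Theorem~\ref{tool} follows.

\section{Proof of Theorem~\ref{main}}

We first construct the schedules.

\begin{lemma}\label{sched}
{\rm(i)} Let $k>s$ and $\phi_{s,k}n^s\leq d<\phi_{s,k-1}n^s$. Then there is a balanced schedule of length $k$ with all $\delta_j\leq0$. If $k>s+1$, there is also one of length $k-1$ with all $\delta_j\geq0$.

{\rm(ii)} If $d=\lfloor d^*\rfloor<d^*$, there are balanced schedules of arbitrarily large length with all $\delta_j\geq0$.
\end{lemma}

\begin{proof}
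Write $r_j=m_j/m_{j-1}$. These ratios satisfy (\ref{rec}) with $x$ replaced at step $j$ by $d+\delta_j/m_{j-s}$. Put $w_j=m_{j-s-t}$ for $j>s+t$ and $w_j=0$ otherwise. Put also $\eta=2(\phi n/2)^{-t}$. As long as the ratios are at least $\phi n/2$, we have $2w_j\leq\eta m_{j-s}$.

\medskip\noindent{\it Targets.}
We choose $E_s,\dots,E_{K-1}$ in turn so that $m^*_j\leq m_j\leq m^*_j+w_j$, where
\begin{align*}
m_j^*&=\max\{nm_{j-1}-dm_{j-s}+w_j,\ \lceil\phi nm_{j-1}/2\rceil\}&&\text{in (i), for }K=k,\\
m_j^*&=nm_{j-1}-dm_{j-s}-2w_j&&\text{in (i), for }K=k-1,\\
m_j^*&=nm_{j-1}-(d+1)m_{j-s}&&\text{in (ii)}.
\end{align*}
In (ii) we do this only up to the first index $j_0$ with $r_{j_0}\leq r^*$.

Let us check that in (i) this gives what we need. If $k\leq t$, all the $w_j$ involved vanish. If $k>t$, Lemma~\ref{dio} gives
$$
\phi_{s,k}n^s+\eta<d<\phi_{s,k-1}n^s-\eta.
$$
In both cases, the comparison principle and (\ref{low}) show that $r_j$ and $m_j^*/m_{j-1}$ exceed $\phi n$ for $j\leq k-2$. Hence the second entry of the maximum can be used only at $j=k-1$. For $j<K$, the number $\delta_j$ has the required sign and $|\delta_j|\geq w_j$.

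For the last step, $m_K=0$ and
$$
\delta_K/m_{K-s}=nr_{K-1}\cdots r_{K-s+1}-d.
$$
If $K=k$ and the second entry of the maximum was used, this is less than $-d^*/3$. Otherwise, if $k\leq t$, then $\delta_K=c_K(d)$, which has the required sign. If $k>t$, compare with $x=\phi_{s,k}n^s$ when $K=k$, and with $x=d+\eta$ when $K=k-1$. The displayed quantity is then at most $-\eta$ in the first case and at least $\eta$ in the second.

In (ii), all the ratios before $j_0$ exceed $r^*$. So (\ref{rec}) gives $r_{j_0}\geq r^*-O(n^{1-s})$. Lemma~\ref{gaps} applies, with $x=d$ in (i) and $x=d+1$ in (ii), except at a step that uses the second entry of the maximum. It applies equally with the last ratio replaced by its target.

\medskip\noindent{\it Meeting the targets.}
Start with the smallest permitted $E_j$ containing $E_{j-1}$, and let $m'_j$ be the resulting count. We need $m'_j\geq m^*_j$.

For any choice of $E_j$,
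\begin{equation}\label{rough}
r_j=n-|Y_j|+O(n^{1-1/(6s)+o(1)}).
\end{equation}
This settles $j=s$ and shows that $|Y_s|\geq\phi n/2$. It also settles the step that uses the second entry of the maximum. It settles the steps $j\leq2(s+t)$ too, because there the target lies at least $n^{1-o(1)}$ below $r_{j-1}$ by Lemma~\ref{gaps}.

For $j>2(s+t)$, sorting admissible words by their last letter gives
$$
r_j=A-\frac p{r_{j-1}}+\sum_{\Xi_h,\ h\geq2}\frac{A_{\Xi_h}}{r_{j-1}\cdots r_{j-h+1}}.
$$
Here $A$ is the number of non-special letters outside $Y_j\cup Z$. The coefficient $A_{\Xi_h}$ counts the words in $\Xi_1\cdots\Xi_h$ that do not end in a dead coin. The sum has $n^{o(1)}$ terms, each at most $\beta$. If $E_j=E_{j-1}$, the same formula with shifted indices gives $r_{j-1}$. Therefore
\begin{equation}\label{lip}
\Bigl|\frac{m'_j}{m_{j-1}}-r_{j-1}\Bigr|\leq n^{-1/(6s)+o(1)}\max_{1\leq a\leq s+t}|r_{j-a}-r_{j-a-1}|.
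\end{equation}
By Lemma~\ref{gaps}, the right-hand side is $o(g)$, where $g=r_{j-1}-m^*_j/m_{j-1}$. Thus $0\leq m'_j-m^*_j\leq2gm_{j-1}$.

Now enlarge $E_j$ greedily, keeping $m_j\geq m_j^*$. First add letters to $Y_j$. Each lowers $m_j$ by $m_{j-1}$. The letters of $Y$ do not run out, since $|V\setminus Y|<\phi n/2$.

Then add coins, one chain after another. A coin of a chain of length $s+i$ lowers $m_j$ by $m_{j-s-i}$ or by $\theta m_{j-s-i}$ if $j\geq s+i$, and by $1$ otherwise. We use the chains in the order corresponding to the values
$$
m_{j-s},\quad\theta m_{j-s-1},\quad m_{j-s-1},\quad\dots,\quad\theta m_{j-s-t},\quad m_{j-s-t}.
$$
The last value is $1$ for $j\leq s+t$. So we end with $m_j-m_j^*\leq w_j$, provided that the coins do not run out.

Each value is at most $\theta$ times the next. Hence every chain except the first loses at most $\theta$ coins per step, and $O(n^{(s+1)/2})$ coins in all. The first chain loses at most $n^{s-1}\min\{1,(m'_j-m_j^*)/m_{j-1}\}$ coins at step $j$. By Lemma~\ref{gaps}, its total loss is $O(n^{s-1/2})$. Both totals are less than $\beta^s\geq n^{s-1/3}$. This proves (i).

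\medskip\noindent{\it The continuation in {\rm(ii)}.}
For $j\leq j_0$ we have $\delta_j\geq(1-\eta)m_{j-s}$. By Lemma~\ref{gaps}, $g_{j_0}=O(n^{1-s})$. Hence $j_0>2(s+t)$, and the last $s+t$ gaps are at most $n^{1-s+o(1)}$.

Put $E_j=E_{j_0}$ for $j_0<j<K$, with $K>j_0$ arbitrary. By (\ref{lip}), the maximum of $|r_j-r_{j-1}|$ over a run of $s+t$ indices shrinks by a factor $n^{-1/(6s)+o(1)}$ from each run to the next. So $r_j=r_{j_0}+o(n^{1-s})$, uniformly for $j_0\leq j<K$. It follows that for $j_0<j<K$
$$
\frac{\delta_j}{m_{j-s}}=r_{j-1}\cdots r_{j-s+1}(n-r_j)-d\geq F(r_{j_0})-d-o(1)\geq d^*-d-o(1)\geq\frac{s^{-s}}2.
$$
At $j=K$ the quotient is of order $n^s$ and positive. The schedule is therefore balanced.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
By Theorem~GS and semicontinuity, it suffices to find, for each $j$, one algebra with $\dim R_j$ at most the stated value. Write $c_j=c_j(d)$. The definition of $\delta_j$ gives
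$$
c_j=m_j+\sum_{i=s}^j\delta_ic_{j-i}\qquad(j\leq K).
$$
If all $\delta_i\geq0$, then (\ref{ineq}) and induction give $\dim R_j\leq c_j$ for $j\leq K$. If all $\delta_i\leq0$, then (\ref{ineq}) gives $\dim R_K\leq m_K=0$.

Degrees $j\leq s$ and the case $d=n^s$ are trivial. For $d^*<d<n^s$, take $k$ as in Lemma~\ref{sched}(i). The two schedules give an algebra with $R_k=\{0\}$ and an algebra with $\dim R_j\leq c_j$ for all $j<k$, as required.

Now let $d=\lfloor d^*\rfloor$. If $d<d^*$, apply Lemma~\ref{sched}(ii). If $d=d^*$, then $s$ divides $n$. Split the generators into sets $A$ and $B$ with $|A|=n/s$. The $d^*$ monomials in $AB^{s-1}$ have no overlaps, so they define an algebra with Hilbert series $(1-nz+dz^s)^{-1}$, see \cite{ani2}.

Finally, let $d<\lfloor d^*\rfloor$. Take one of the algebras $R$ just obtained, and form $R'$ by omitting $e=\lfloor d^*\rfloor-d$ of its relations. The kernel of $R'\to R$ is spanned by the sets $wfR'$, where $f$ is an omitted relation and $w$ runs over lifts of a homogeneous basis of $R$. Hence
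$$
H_{R'}\leq H_R+ez^sH_RH_{R'}.
$$
The two Golod--Shafarevich series satisfy this relation with equality. By induction, $\dim R'_j\leq c_j$ in all degrees up to which $R$ attains its bound.
\end{proof}

Corollary~\ref{cor} follows from Theorem~\ref{main}, Theorem~GS and the definition of $\phi_{s,k}$.

\bigskip

Unlike Theorem~IS, our construction needs many generators and a large field. The following statement, which for $s=2$ contains both conjectures of \cite{is}, is not proved here in full.

\begin{conj}
For all $n\geq1$ and $k\geq s\geq2$, and over every field, there is a $k$-step nilpotent algebra with $n$ generators and $\lceil\phi_{s,k}n^s\rceil$ relations of degree $s$.
\end{conj}

\end{document}
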